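\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise]{cleveref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}

\title{Singular measures with Fabry gaps and no large parallelepipeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a set $E$ of integers, with gaps tending to infinity and no parallelepiped of dimension four, such that every integrable function on the circle has the same Fourier coefficients outside $E$ as some singular measure. Hence the F.~and M.~Riesz theorem does not extend to spectra with Fabry gaps, and a small $2$ set need not be a Riesz set. The set $E$ is also not $\Lambda(p)$ for any $p>0$, so the necessary condition of Miheev, Fournier--Pigno and Hare is never sufficient. The proof combines Siegel's mean value theorem with an approximation property of radial functions in high dimension.
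\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The spectrum of a measure $\mu$ on $\T=\R/\Z$ is the set $\spec\mu=\{n:\widehat\mu(n)\ne0\}$. The theorem of F.~and M.~Riesz says that a measure whose spectrum lies in a half-line is absolutely continuous, and any set of integers with this property is called a \emph{Riesz set}.

Lacunarity gives further examples. Following Rudin \cite{Rudin}, call $E$ a \emph{$\Lambda(p)$ set} if there are $0<r<p$ and $C$ such that $\|P\|_p\le C\|P\|_r$ for all trigonometric polynomials $P$ with spectrum in $E$. A sequence with Hadamard gaps, $\inf n_{k+1}/n_k>1$, is $\Lambda(p)$ for every $p$. Rudin proved that the negative integers remain a Riesz set when a $\Lambda(1)$ set is added to them, and Meyer \cite{Meyer} proved the same for the squares and for the primes.

For a general sequence with Fabry gaps, $n_{k+1}-n_k\to\infty$, one has the following theorem of Wallen \cite{Wallen}, which is close to earlier work of Glicksberg \cite{Glicksberg}:
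\begin{equation}\label{eq:wallen}
\spec\mu\subset\Z_{\le0}\cup\{n_k:k\ge1\}
\quad\Longrightarrow\quad
\mu*\mu\text{ is absolutely continuous}.
\end{equation}
A set of frequencies that forces this conclusion is called a \emph{small $2$ set}. To our knowledge it has remained open whether $\mu$ itself must be absolutely continuous in \eqref{eq:wallen}, and more generally whether every small $2$ set is a Riesz set.

A parallel question concerns additive structure. A \emph{parallelepiped of dimension $d$} is a set of $2^d$ distinct integers of the form
\[
a+x_1h_1+\cdots+x_dh_d,\qquad x\in\{0,1\}^d.
\]
A $\Lambda(p)$ set cannot contain parallelepipeds of arbitrarily large dimension. See Miheev \cite{Miheev}, Fournier and Pigno \cite{FP}, and Hare \cite{Hare}, who treats all $p>0$ and all discrete abelian groups. One may ask whether this condition conversely implies the $\Lambda(p)$ property for some $p$, or the Riesz property.

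We answer all of these questions in the negative with a single set.

\subsection{Main result}
\begin{theorem}\label{thm:main}
Let $(\eps_k)$ be a sequence of positive numbers tending to zero. There is a set $E\subset\Z\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item[(a)] The set $E\cup\{0\}$ contains no parallelepiped of dimension $4$.
\item[(b)] The positive elements $n_1<n_2<\cdots$ of $E$ satisfy $n_{k+1}-n_k\to\infty$ and $n_{k+1}/n_k\ge1+\eps_k$. The same holds for $-E$.
\item[(c)] For every $f\in L^1(\T)$ and $\eps>0$, there are a singular measure $\sigma$ and a function $g\in L^1(\T)$ vanishing outside a set of measure at most $\eps$, both of norm at most $\|f\|_1+\eps$, such that
\[
\widehat\sigma(n)=\widehat g(n)=\widehat f(n)\qquad\text{for all }n\notin E.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The set $E\cup\{0\}$ is a small $2$ set and contains the spectrum of a nonzero singular measure. The polynomials with spectrum in $E$ are dense in $L^p(\T)$ for every $0<p<1$, and $E$ is not $\Lambda(p)$ for any $p>0$.
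\end{corollary}

The ratio condition in (b) is best possible, since Hadamard gaps give a Riesz set. In (a), the dimension cannot be lowered to $2$: each nonzero difference would then occur at most twice, and $E$ would be $\Lambda(4)$. We do not decide the case of dimension $3$, or whether the singular measure in the corollary can be positive.

\subsection{Connections with Menshov's theorem and lattices}
The assertion about $g$ is a correction theorem of Menshov type: an integrable function can be changed on a small set so that its spectrum lies in $E$. The closest results we know of are those of Kozma and Olevskii \cite{KO}. They represent every measurable function by an almost everywhere convergent series whose frequencies have nearly Hadamard gaps.

We borrow a standard device from that subject, which is to attach a separate correcting polynomial $P_j$ to each frequency $j$ of $f$. If the $P_j$ are different dilates of one polynomial, their peaks lie in different places, and the resulting $L^1$ bound is of size $\sum_j|\widehat f(j)|$. This is too large to produce a measure in the limit. Our main step, Lemma~\ref{lem:key}, gives polynomials with pairwise disjoint spectra that are all close in $L^1$ to the \emph{same} function.

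These polynomials come from periodizing radial functions over a random lattice. Such periodizations are familiar from transference theorems and sphere packing \cite{Banaszczyk,CE}. In high dimension the radial Laplacian resembles that of hyperbolic space, whose $L^1$ spectrum fills a region of the complex plane \cite{DST}. Analytic continuation into the corresponding strip lets us confine the frequencies to an arbitrarily narrow shell. At the radius we choose, few lattice points lie in a parallelepiped of dimension $4$.

\section{Notation and preliminaries}

\subsection{Admissible sets}
A map $a$ from $\{0,1\}^4$ to an abelian group is \emph{affine} if $a(x)=a_0+\sum_ix_ih_i$. Equivalently, on each two-dimensional face, the sums of $a$ over the two diagonals agree. We call a finite subset $S$ of the group \emph{admissible} if $0\notin S$ and every affine map
\[
a:\{0,1\}^4\to S\cup\{0\}
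\]
that takes no nonzero value twice is identically zero.

\subsection{Random lattices}
Let $\omega_n$ be the volume of the unit ball in $\R^n$. By Stirling's formula,
\begin{equation}\label{eq:stirling}
\omega_n^{2/n}\sim 2\pi e/n.
\end{equation}
We work in $\R\times\R^n$ with $n$ large, and write $v'$ for the component of $v$ in $\R^n$. Let $\Gamma$ be a random lattice of covolume $D=\omega_n$ in this space, chosen from the invariant probability measure. The mean value formula of Siegel and Rogers \cite{Siegel,Rogers} states that, for $1\le k\le n$ and every Borel function $\Phi\ge0$ on $(\R^{n+1})^k$,
\begin{equation}\label{eq:siegel}
\E\sum_{\substack{v_1,\dots,v_k\in\Gamma\\ \text{linearly independent}}}\Phi(v_1,\dots,v_k)=D^{-k}\int\Phi.
\end{equation}

Let $\Gamma^*$ be the dual lattice, and give the torus $X=\R^{n+1}/\Gamma^*$ its Haar probability measure. For $F\in L^1\cap L^2(\R^{n+1})$, put
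\[
\Pi F(x)=\sum_{w\in\Gamma^*}F(x+w),\qquad
\widehat F(v)=\int F(x)e^{-2\pi i v\cdot x}\,dx.
\]
Then $\|\Pi F\|_{L^1(X)}\le D\|F\|_1$, and the Fourier coefficient of $\Pi F$ at $v\in\Gamma$ is $D\widehat F(v)$. For a Borel set $B$, the case $k=1$ of \eqref{eq:siegel} gives
\begin{equation}\label{eq:parseval}
\E\sum_{0\ne v\in\Gamma\cap B}|D\widehat F(v)|^2=D\int_B|\widehat F|^2.
\end{equation}

\subsection{Radial functions}
Put $R=D^{-2/n}$. To a compactly supported $\psi\in L^2(\R)$ we associate the function on $\R^n$ given by
\[
\phi_\psi(y)=e^{-s/2}\psi(s),\qquad s=n\log(|y|/R).
\]
The image of the measure $D\,dy$ under $y\mapsto s$ is $e^s\,ds$. Hence
\begin{equation}\label{eq:norms}
D\int|\phi_\psi|=\int|\psi(s)|e^{s/2}\,ds,\qquad
D\int|\phi_\psi|^2=\|\psi\|_2^2.
\end{equation}
On radial functions, $\Delta=|y|^{-2}\big(n^2\partial_s^2+n(n-2)\partial_s\big)$. For smooth $\psi$ we therefore have $-\Delta\phi_\psi/(4\pi^2)=\phi_{L_n\psi}$, where
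\[
L_n=\Big(\frac{n}{2\pi R}\Big)^2e^{-2s/n}\Big(\frac14-\partial_s^2+\frac2n\partial_s-\frac1n\Big).
\]
By \eqref{eq:stirling}, the coefficients of $L_n$ and all their derivatives converge locally uniformly to those of
\[
L=e^2\big(\tfrac14-\partial_s^2\big).
\]
Plancherel's theorem now shows that, for each fixed $\psi\in C_c^\infty(\R)$ and each polynomial $Q$,
\begin{equation}\label{eq:limit}
D\int_{\R^n}|Q(|\xi|^2)|^2|\widehat{\phi_\psi}(\xi)|^2\,d\xi
=\|Q(L_n)\psi\|_2^2\longrightarrow\|Q(L)\psi\|_2^2
\qquad(n\to\infty).
\end{equation}

Define a seminorm on $L^2(\R)$ by
\[
\|\psi\|_*=\inf\Big\{\int|\psi_1(s)|e^{s/2}\,ds+\|\psi_2\|_2:\ \psi=\psi_1+\psi_2\Big\}.
\]
If $\psi$ has compact support, we may restrict $\psi_1$ and $\psi_2$ to that support. For a Schwartz function $\chi$ on $\R$, let $T(\chi,\psi)$ be $\Pi(\chi\otimes\phi_\psi)$ minus its mean. By \eqref{eq:parseval} and \eqref{eq:norms},
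\begin{equation}\label{eq:T}
\|T(\chi,\psi)\|_1\le2\|\chi\|_1\int|\psi(s)|e^{s/2}\,ds,\qquad
\E\|T(\chi,\psi)\|_2^2=\|\chi\|_2^2\|\psi\|_2^2.
\end{equation}
Together these give
\begin{equation}\label{eq:Tstar}
\E\|T(\chi,\psi)\|_1\le\big(2\|\chi\|_1+\|\chi\|_2\big)\|\psi\|_*.
\end{equation}

\section{Proof of \cref{thm:main}}

\subsection{Approximation from a narrow shell}
We first show that any radial profile can be replaced, at small cost in $\|\cdot\|_*$, by one whose Fourier transform is essentially carried by a prescribed shell.

\begin{lemma}\label{lem:shell}
Let $\psi_0\in L^2(\R)$, let $I\subset(e^2/4,\infty)$ be a nonempty bounded open interval, and let $\delta>0$. There is $\psi\in C_c^\infty(\R)$ such that $\|\psi-\psi_0\|_*<\delta$ and, for all large $n$,
\[
D\int_{|\xi|^2\notin I}|\widehat{\phi_\psi}(\xi)|^2\,d\xi<\delta^2.
\]
\end{lemma}

\begin{proof}
Write $I=(c-\tau,c+\tau)$. Choose a nonempty open interval $J$ on which $|e^2(\frac14+x^2)-c|\le\tau/2$. Let $V$ be the space of functions
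\[
\psi(s)=\int\theta(x)e^{ixs}\,dx,\qquad\theta\in C_c^\infty(J).
\]
We claim that $V$ is dense in $L^2(\R)$ for $\|\cdot\|_*$. If not, the Hahn--Banach theorem gives a nonzero linear functional that vanishes on $V$ and is bounded by $\|\cdot\|_*$. It has the form $\psi\mapsto\int\psi\eta$, where $\eta\in L^2(\R)$ and $|\eta(s)|\le e^{s/2}$ almost everywhere. Thus
\[
H(z)=\int\eta(s)e^{izs}\,ds
\]
is holomorphic for $0<\Im z<1/2$. As $b\downarrow0$, we have $\eta(s)e^{-bs}\to\eta(s)$ in $L^2$, so $H(\cdot+ib)$ converges in $L^2$. The limit vanishes almost everywhere on $J$, because $\eta$ annihilates $V$. Convolve $H$ in the real direction with a smooth function of small support. The result is continuous up to the real axis and vanishes on an interval there, so it is zero by Schwarz reflection. It follows that $H=0$ and $\eta=0$, a contradiction.

Choose $\psi\in V$ with $\|\psi-\psi_0\|_*<\delta$, and put $Q(x)=((x-c)/\tau)^k$. Since $L$ multiplies $e^{ixs}$ by $e^2(\frac14+x^2)$, we can fix $k$ so that
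\[
\|Q(L)\psi\|_2\le2^{-k}\|\psi\|_2<\delta.
\]
The space $C_c^\infty(\R)$ is dense in the Schwartz space, and $\|\cdot\|_*\le\|\cdot\|_2$. We may therefore replace $\psi$ by an element of $C_c^\infty(\R)$ that still satisfies $\|\psi-\psi_0\|_*<\delta$ and $\|Q(L)\psi\|_2<\delta$. As $|Q|\ge1$ outside $I$, the lemma follows from \eqref{eq:limit}.
\end{proof}

\subsection{Removing the parallelepipeds}
Note that $1.847<e^2/4<1.85$. Fix $A>0$, independent of $n$, and set
\[
\Omega=(-A,A)\times\{\xi\in\R^n:1.847<|\xi|^2<1.85\}.
\]
Call $v\in\Gamma\cap\Omega$ \emph{bad} if there are $h_1,\dots,h_4\in\Gamma$ such that $v,h_1,\dots,h_4$ are linearly independent and
\begin{equation}\label{eq:bad}
v+x_1h_1+\cdots+x_4h_4\in\Omega\qquad\text{for all }x\in\{0,1\}^4.
\end{equation}
Call $\Gamma$ \emph{separated} if it has no nonzero point in $[-2A,2A]\times\{|\xi|<1/2\}$. By \eqref{eq:siegel}, this holds with probability at least $1-4A\,2^{-n}$.

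\begin{lemma}\label{lem:admissible}
Suppose that $\Gamma$ is separated, that $S\subset\Gamma\cap\Omega$ has no bad point, and that $S\cap(-S)=\varnothing$. Then $S$ is admissible.
\end{lemma}

\begin{proof}
Let $a(x)=a_0+\sum_ix_ih_i$ map $\{0,1\}^4$ to $S\cup\{0\}$. Suppose that $a$ is not identically zero and takes no nonzero value twice. Then every $h_i$ is nonzero.

Assume first that $a$ has a zero. Two distinct zeros cannot agree in a coordinate $i$, since changing that coordinate in both would give the value $h_i$, or the value $-h_i$, twice. Hence some three-dimensional face contains exactly one zero. The function $|a(x)'|^2$ is a quadratic polynomial in $x$, so its alternating sum over this face vanishes. This is impossible, because $4\cdot1.847>3\cdot1.85$.

Thus $a$ takes all its values in $S$. Write them as $u_0\pm u_1\pm\cdots\pm u_4$, with $2u_i=h_i$ for $i\ge1$. The vector $2u_0$ is a sum of two elements of $S$, so it is also nonzero. Each $2u_i$ lies in $\Gamma$ and has first coordinate in $[-2A,2A]$. Therefore $|u_i'|^2\ge1/16$ for $0\le i\le4$. For $i\ne j$ we have
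\[
2\,u_i'\cdot u_j'=2^{-5}\sum_{t\in\{\pm1\}^5}t_it_j\,|t_0u_0'+\cdots+t_4u_4'|^2.
\]
The squared norms lie in an interval of length $0.003$, so $|u_i'\cdot u_j'|\le0.001$. The Gram matrix of $u_0',\dots,u_4'$ is then strictly diagonally dominant. Hence $a_0,h_1,\dots,h_4$ are linearly independent and $a_0$ is bad, a contradiction.
\end{proof}

\begin{lemma}\label{lem:bad}
For all large $n$ and all $F\in L^1\cap L^2(\R^{n+1})$,
\[
\E\sum_{v\text{ bad}}|D\widehat F(v)|^2\le0.99^n\,D\|F\|_2^2.
\]
\end{lemma}

\begin{proof}
For $v\in\Omega$, let $W(v)$ be the volume of the set of $(h_1,\dots,h_4)$ satisfying \eqref{eq:bad}. By \eqref{eq:siegel} with $k=5$, it is enough to show that $W(v)\le0.99^nD^4$.

Put $z_i=h_i'/2$. Averaging the squared norms in \eqref{eq:bad} gives
\[
\Big|v'+\sum_{i=1}^4z_i\Big|^2+\sum_{i=1}^4|z_i|^2<1.85.
\]
As a function on $\R^{4n}$, the left side has minimum $|v'|^2/5>0.3694$, and its quadratic part has determinant $5^n$. The first coordinate of each $h_i$ ranges over an interval of length $2A$. Consequently
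\[
W(v)\le(2A)^4\,2^{4n}\,5^{-n/2}\,\omega_{4n}\,(1.4806)^{2n}.
\]
By \eqref{eq:stirling}, $\omega_{4n}/\omega_n^4=(1/16+o(1))^n$. Since $1.4806^2/\sqrt5<0.981$, the required bound follows.
\end{proof}

\subsection{Completion of the proof of \cref{thm:main}}
We combine the three lemmas and pass to the circle.

\begin{lemma}\label{lem:key}
Let $N\ge1$ and $\eps>0$. There are a continuous function $G\ge0$ on $\T$, vanishing outside a set of measure less than $\eps$, and trigonometric polynomials $P_1,\dots,P_N$ such that
\[
\|1+P_j-G\|_1<\eps\qquad(1\le j\le N).
\]
The spectra of the $P_j$ are pairwise disjoint, and their union is admissible.
\end{lemma}

\begin{proof}
We first construct these functions on $X$. Choose nonnegative $\chi,\psi_0\in C_c^\infty(\R)$, supported in $[0,1]$ and $(-\infty,\log\eps)$ respectively, with $\int\chi=\int\psi_0(s)e^{s/2}\,ds=1$. Then
\[
G=\Pi(\chi\otimes\phi_{\psi_0})=1+T(\chi,\psi_0)
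\]
is continuous and nonnegative, and its closed support has measure less than $\eps$.

Put $\delta=\eps/(14N)$. Choose $A>0$ and Schwartz functions $\chi_+,\chi_-$, with Fourier transforms supported in $(0,A)$ and $(-A,0)$, such that
\begin{equation}\label{eq:chi}
\|\chi-\chi_+-\chi_-\|_2\,\|\psi_0\|_2<\delta.
\end{equation}
Fix $K>\max_\pm(2\|\chi_\pm\|_1+\|\chi_\pm\|_2)$. Take $2N$ pairwise disjoint nonempty open intervals $I_{j,\pm}\subset(e^2/4,1.85)$. Let $\psi_{j,\pm}$ be given by Lemma~\ref{lem:shell} for $\psi_0$, $I_{j,\pm}$ and $\delta/K$. None of these choices depends on $n$.

Let $P_{j,\pm}$ be the part of the Fourier series of $T(\chi_\pm,\psi_{j,\pm})$ on those $v\in\Gamma\cap\Omega$ that are not bad and satisfy $|v'|^2\in I_{j,\pm}$. By \eqref{eq:Tstar}, \eqref{eq:parseval} and Lemma~\ref{lem:bad}, for large $n$,
\[
\E\|P_{j,\pm}-T(\chi_\pm,\psi_0)\|_1
\le\delta+\delta+0.99^{n/2}K\|\psi_{j,\pm}\|_2\le3\delta.
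\]
Set $P_j=P_{j,+}+P_{j,-}$. With \eqref{eq:T} and \eqref{eq:chi}, this gives $\E\|1+P_j-G\|_1\le7\delta$. By Markov's inequality, $\sum_j\|1+P_j-G\|_1<\eps$ with probability at least $1/2$. Fix a large $n$ and a separated lattice for which this holds.

The spectra of the $P_j$ are disjoint, since the intervals are. Let $S$ be their union. For $v\in S$, the value of $|v'|$ determines the sign of the first coordinate of $v$. Hence $S\cap(-S)=\varnothing$, and $S$ is admissible by Lemma~\ref{lem:admissible}.

Now identify $\Gamma$ with $\Z^{n+1}$ and $X$ with $\T^{n+1}$. For a large integer $M$, compose all the functions with the map $x\mapsto(x,Mx,\dots,M^nx)$ from $\T$ to $X$. A frequency $v$ becomes $\pi_M(v)=\sum_{i=0}^nv_iM^i$. Each fixed $v\ne0$ has $\pi_M(v)\ne0$ for large $M$, so the image of Lebesgue measure converges weakly to Haar measure on $X$. The strict bounds on the norms and on the measure of the closed support therefore persist for large $M$. Finally, put $S_0=S\cup\{0\}$. For large $M$, the map $\pi_M$ is injective on $S_0+S_0$. The spectra then remain disjoint, and each affine map into $\pi_M(S_0)$ lifts to an affine map into $S_0$. Thus $\pi_M(S)$ is admissible.
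\end{proof}

For each $m\ge1$, apply Lemma~\ref{lem:key} with $N=2m+1$ and $\eps=1/m$. Denote the resulting functions by $G_m$ and $P_{m,j}$, where $|j|\le m$. Let $S_m$ be the union of the spectra, and choose $M_m\ge1$ with $S_m\subset[-M_m,M_m]$. Put $B=10+\max_k\eps_k$.

We build $E$ in stages. At stage $m$, first add single nonzero integers of alternating signs, each more than $B$ times as large in absolute value as all earlier elements. Continue until there are at least $k_m\ge m$ elements of each sign, where $\eps_k\le1/(4M_m)$ for all $k\ge k_m$. Next choose an integer $q_m$ exceeding both $2Bm$ and $2B$ times the absolute value of every earlier element. Add the block
\[
E_m=\bigcup_{|j|\le m}\big(j+q_m\spec P_{m,j}\big).
\]

Since the spectra are disjoint, distinct elements of $E_m$ differ by at least $q_m/2$. Their absolute values lie between $q_m/2$ and $2q_mM_m$. So consecutive elements of the same sign in $E_m$ have ratio at least $1+1/(4M_m)$, and all other consecutive ratios are at least $B$. This proves (b).

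To prove (a), suppose that $E\cup\{0\}$ contains a parallelepiped of dimension $4$. Consider the last single integer or block that meets it. It cannot be a single integer, which is too large to satisfy $x_1+x_2=x_3+x_4$ with three earlier elements or $0$. So it is a block $E_m$. For a vertex $x$, let $\zeta(x)$ be the integer nearest to $x/q_m$. Then $|x-q_m\zeta(x)|<q_m/10$, so $\zeta$ preserves all relations $x_1+x_2=x_3+x_4$ among the vertices. Also, $\zeta$ maps $E_m$ injectively into $S_m$ and sends the other vertices to $0$. This contradicts the admissibility of $S_m$.

The next lemma contains the assertion about $g$ in (c).

\begin{lemma}\label{lem:correction}
Let $f\in L^1(\T)$ and $\delta>0$. Let $\mathcal W$ be a finite set of continuous functions $\T\to[0,1]$ containing the constant $1$. There is $g\in L^1(\T)$ such that $\widehat g=\widehat f$ outside $E$ and
\[
|\{g\ne0\}|\le\delta,\qquad
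\int w|g|\le\int w|f|+\delta\quad(w\in\mathcal W).
\]
\end{lemma}

\begin{proof}
We first obtain the two inequalities together with the weaker identity $\widehat g+\widehat r=\widehat f$ outside $E$, where $\|r\|_1\le\delta$. Choose a trigonometric polynomial $u$ with $\|f-u\|_1\le\delta/2$. For $m\ge\deg u$, put
\[
g(x)=u(x)G_m(q_mx),\qquad
U(x)=\sum_{|j|\le m}\widehat u(j)e^{2\pi ijx}P_{m,j}(q_mx),\qquad
r=f+U-g.
\]
The spectrum of $U$ lies in $E_m$, and
\[
|\{g\ne0\}|\le\frac1m,\qquad
\|r\|_1\le\frac\delta2+\frac1m\sum_j|\widehat u(j)|.
\]
Each $P_{m,j}$ has mean zero, so $\int G_m\to1$. Since $G_m\ge0$ and $q_m\to\infty$, the measures $G_m(q_mx)\,dx$ converge weakly to $dx$. Hence $\int w|g|\to\int w|u|\le\int w|f|+\delta/2$, and any large $m$ will do.

Now set $r_0=f$ and $\delta_k=2^{-k-1}\delta$. For $k\ge1$, apply this weaker statement to $r_{k-1}$ and $\delta_k$, obtaining $g_k$ and $r_k$. For $k\ge2$ we have $\|g_k\|_1\le\delta_{k-1}+\delta_k$, and $r_k\to0$ in $L^1$. The sum $g=\sum_kg_k$ has all the required properties.
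\end{proof}

It remains to find $\sigma$. Starting from $f_0=f$, we construct $f_k\in L^1(\T)$ and continuous functions $w_k:\T\to[0,1]$ such that $\widehat{f_k}=\widehat f$ outside $E$ and
\begin{equation}\label{eq:induction}
\|f_k\|_1<\|f\|_1+\eps,\qquad
\int w_i|f_k|<2^{-i},\qquad
\int(1-w_i)<2^{-i}\qquad(1\le i\le k).
\end{equation}
To get $f_k$, apply Lemma~\ref{lem:correction} to $f_{k-1}$ with $\mathcal W=\{1,w_1,\dots,w_{k-1}\}$. Take $\delta<2^{-k}$ small enough to preserve the earlier strict inequalities. The zero set of $f_k$ has measure greater than $1-2^{-k}$. Approximating its indicator almost everywhere by continuous functions with values in $[0,1]$ gives $w_k$.

Let $\sigma$ be a weak-$*$ limit point of the measures $f_k\,dx$. Then $\widehat\sigma=\widehat f$ outside $E$. By \eqref{eq:induction} and lower semicontinuity,
\[
\|\sigma\|\le\|f\|_1+\eps,\qquad\int w_i\,d|\sigma|\le2^{-i}\quad(i\ge1).
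\]
Thus $w_i\to0$ almost everywhere for $|\sigma|$, while $w_i\to1$ almost everywhere for Lebesgue measure. So $\sigma$ is singular, and \cref{thm:main} is proved.

\subsection{Consequences for Riesz sets and $\Lambda(p)$ sets}
We finish with the proof of Corollary~\ref{cor:main}. By (b) and \eqref{eq:wallen}, $E\cup\{0\}$ is a small $2$ set. Taking $f=1$ in (c) gives a singular measure $\sigma$ with $\widehat\sigma(0)=1$ and spectrum in $E\cup\{0\}$.

Let $0<p<1$, and let $f$ and $g$ be as in (c). The function $f-g$ has spectrum in $E$, and so do its Fej\'er means, which converge to it in $L^1$. By H\"older's inequality,
\[
\|g\|_p\le\eps^{1/p-1}\big(\|f\|_1+\eps\big).
\]
As $\eps$ is arbitrary and $L^1$ is dense in $L^p$, the polynomials with spectrum in $E$ are dense in $L^p$. If they satisfied $\|P\|_p\le C\|P\|_r$ for some $r<p$, then every function in $L^p$ would satisfy the same inequality. This fails for indicators of short arcs. Hence $E$ is not $\Lambda(p)$ for any $p<1$. Since a $\Lambda(p)$ set is $\Lambda(p')$ for every $p'<p$ \cite{Rudin}, it is not $\Lambda(p)$ for any $p>0$.

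\end{document}
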